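\documentclass{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof} }%
{\hfill $\Box$ \end{trivlist}}
\newenvironment{dfn}{\begin{trivlist}\item[]{\bf Definition}\em }%
{\end{trivlist}}
\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark} }%
{\end{trivlist}}
\newenvironment{exm}{\begin{trivlist}\item[]{\bf Example} }%
{\end{trivlist}}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\H{{\mathrm H}}
\def\O{{\cal O}}
\def\F{{\cal F}}
\def\rk{\operatorname{rank}}
\def\Gr{{\mathrm{Gr}}}

\begin{document}

\title{Fibrations on manifolds of large dimension\\
with trivial canonical bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a projective $2n$-fold with trivial canonical bundle,
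fibred by abelian varieties over $\P^n$. For $n=2$ it may be a
Calabi-Yau manifold, even if the generic fibre is simple. We prove
that once $n$ exceeds an absolute constant, $X$ is irreducible
holomorphic symplectic if and only if the generic fibre is simple and
the local monodromies $T$ satisfy $\rk(T-1)\leq 2$. For fibrations
with mild degenerations, $n\geq 265$ is enough. The main tool is a
bound on the number of singular points of a variation of Hodge
structure of K3 type, independent of its rank and its lattice.
\end{abstract}

\section{Introduction}

An irreducible holomorphic symplectic manifold is a simply-connected
compact K{\"a}hler $2n$-fold whose holomorphic two-forms are the
multiples of one non-degenerate form. By
Matsushita~\cite{matsushita99}, a non-trivial fibration on such a
manifold is Lagrangian, and its smooth fibres are abelian varieties of
dimension $n$. The base is now known to be
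$\P^n$~\cite{hwang,openai,liu}.

Sawon~\cite{sawon} asked for a converse in dimension four: which
fibrations by abelian surfaces over $\P^2$ have irreducible
holomorphic symplectic total spaces? He showed that triviality of the
canonical bundle is far from sufficient, as five different holonomy
groups occur. Even among fibrations by Jacobians with mild
degenerations there is a family of Calabi-Yau four-folds, first
constructed by Markushevich~\cite{markushevich}.

In this article we answer the question in all large dimensions, where
the outcome is the opposite. Call an abelian fibration over $\P^n$
{\em simple\/} if the Albanese variety $A$ of its generic fibre is a
simple abelian variety over the field $\C(\P^n)$. Write $T$ for the
local monodromy on $\H^1$ of a smooth fibre around a hypersurface in
$\P^n$, and $\Delta$ for the union of the hypersurfaces with $T\neq 1$.

\begin{thm}
\label{main}
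There is a constant $n_0$ with the following property. Let $X$ be a
projective manifold of dimension $2n>2n_0$ with trivial canonical
bundle, fibred by abelian varieties over $\P^n$. Then $X$ is an
irreducible holomorphic symplectic manifold if and only if
\begin{enumerate}
\item the fibration is simple, and
\item $\rk(T-1)\leq 2$ around every component of $\Delta$.
\end{enumerate}
\end{thm}

Both conditions were known to be necessary; the second says that
general singular fibres degenerate no more than the fibres of an
elliptic surface. What is new is that they force the existence of a
symplectic form. We do not assume flatness, a section, or any
particular polarization type.

Theorem~\ref{main} follows from a dichotomy that holds in every
dimension. We consider three hypotheses on the fibration.
\begin{itemize}
\item[(K)] $\rk(T-1)\leq 2$ around every component of $\Delta$.
\item[(S)] There are local sections outside a subset of codimension
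  two in $\P^n$, and no component of $\Delta$ is a hyperplane.
\item[(M)] $\rk(T-1)=1$ around every component of $\Delta$, and the
  singularities of a general plane section of $\Delta$ are double
  points.
\end{itemize}
Hypothesis (S) puts no bound on the ranks of the local
monodromies. Hypothesis (M), a special case of (K), is our version of
mild degenerations.

\begin{thm}
\label{dichotomy}
Let $X$ be a projective manifold of dimension $2n\geq 4$ with
$K_X\cong\O_X$ and $\H^1(X,\O_X)=0$, fibred by abelian varieties over
$\P^n$. Assume (K) or (S). Then either
\begin{enumerate}
\item $X$ is an irreducible holomorphic symplectic manifold,
\item or $A$ contains a non-zero abelian subvariety of dimension at
  most $n_0$.
\end{enumerate}
Under hypothesis (M) one can replace $n_0$ by $264$.
\end{thm}

The proof occupies Sections~2 to~5. The cohomology of the fibration
along a line in $\P^n$ is a Hodge structure of K3 type, i.e., of
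weight two with $h^{2,0}=1$. If its $(2,0)$-part is constant as the
line moves, then $X$ is symplectic (Section~3). Otherwise a pencil of
lines gives a variation over $\P^1$ whose Hodge bundle has degree at
most one, and whose singular points are projectively dual to those of
the fibration (Section~5). We then use the following result, proved in
Section~4. Here $E(W)$ is the extension of $W^{2,0}$ by
square-integrable sections.

\begin{thm}
\label{theta}
For each $m\geq 1$ there is a constant $c(m)$ with the following
property. Let $W$ be a polarized integral variation of Hodge structure
of K3 type on the complement of a finite set $S$ in a smooth
projective curve $C$. Suppose that its very general fibre has no
non-zero rational $(1,1)$-class. Then
$$\#\{s\in S\mid 1\leq\rk(T_s-1)\leq m\}\leq c(m)\deg E(W).$$
One can take $c(1)=e^{2\pi}<536$.
\end{thm}

This goes in the direction opposite to the Arakelov inequalities. For
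comparison, a general pencil of quartic surfaces has $108$ singular
fibres and $\deg E=1$. Examples in Section~6 show that
Theorem~\ref{main} fails without simplicity, for $n=2$, and when
$\P^n$ is replaced by a quadric. Our $n_0$ is very large, and we do
not determine the true threshold.

Abelian fibrations on Calabi-Yau manifolds were studied through their
Hodge bundles by Zhang and Zuo~\cite{zz}. Engel, Filipazzi, Greer,
Mauri, and Svaldi~\cite{efgms} proved that they are birationally
bounded in each fixed dimension; our results instead bound the
dimension. Lagrangian fibrations were restricted to lines by
Koll{\'a}r and Sacc{\`a}~\cite{ks}. The work closest to ours in method
is that of Fu, Wang, and Zheng~\cite{fwz1,fwz2}, who use cohomology
along lines and the Radon transform to bound $b_2$ of a holomorphic
symplectic manifold. For them the two-form is given, and the variable
cohomology has finite monodromy. We deal with the complementary
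case. The proof of Theorem~\ref{theta} uses Kudla's Green
function~\cite{kudla} for the form of Kudla and Millson~\cite{km},
whose theta series over degenerating curves were studied by
Garc{\'\i}a~\cite{garcia}.

\section{Manifolds with trivial canonical bundles}

\subsection{Hodge bundles}

A {\em variation\/} will mean a polarized variation of rational Hodge
structure whose monodromy preserves a lattice. We use the following
facts~\cite{deligne71,deligne87,schmid}. Variations are semisimple,
and they extend across loci with trivial local monodromy. The isotypic
components of the underlying rational or real local system are
sub-variations. A real variation with relatively compact monodromy has
locally constant period map. We also use Zariski's theorem that
restriction to a general line does not change the monodromy group of a
local system on a Zariski open subset of projective space.

Let $H$ be a variation on $C\backslash S$, either of weight $w=1$ or
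of K3 type, with $w=2$. Let $E(H)$ be the extension of $H^{w,0}$ to
$C$ by the sections whose Hodge norm is locally square-integrable. It
is the top Hodge piece of the Deligne extension with residues in
$(-1,0]$. By Schmid~\cite{schmid}, if $t$ is a coordinate at $s\in S$
then $E(H)$ has a local frame with
$$\|e_i\|^2\asymp|t|^{-2\alpha_i}\bigl|\log|t|\bigr|^{k_i},\qquad
\|e_1\wedge e_2\wedge\cdots\|\asymp\prod\|e_i\|,$$
where $0\leq\alpha_i<1$ and $k_i\geq 0$. In weight one, the
eigenvalues of $T_s$ are the numbers $e^{\pm 2\pi i\alpha_i}$. In K3
type there is a single exponent $\alpha$, and $e^{\pm 2\pi i\alpha}$
are the eigenvalues of the semisimple part of $T_s$ on the limit of
$H^{2,0}$ and on its conjugate. Put $\alpha(s)=\sum_i\alpha_i$. If
$\Omega\geq 0$ is the Chern form of $\det H^{w,0}$, then
\begin{equation}
\label{degree}
\deg E(H)=\int_C\Omega+\sum_{s\in S}\alpha(s).
\end{equation}

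\begin{dfn}
In Sections~2, 3, and~5, $X$ is a projective manifold of dimension
$2n\geq 4$ with $K_X\cong\O_X$, and $\pi:X\rightarrow\P^n$ is a
surjective morphism with connected fibres whose general fibre is an
abelian variety. We assume (K) or (S). We write $V$ for the variation
$R^1\pi_*\Q$, $L\subset\P^n$ for a general line, and $X_L$ for the
smooth variety $\pi^{-1}(L)$.
\end{dfn}

Sub-variations of $V$ correspond to abelian subvarieties of $A$. The
monodromy invariants of $V$ are $\H^1(X,\Q)$, by the global invariant
cycle theorem and the rationality of the base.

\begin{lem}
\label{height}
We have $\deg E(V|_L)=n+1$, and $\alpha(s)<1$ for all $s\in L$.
\end{lem}

\begin{prf}
By adjunction $K_{X_L/L}\cong\pi^*\O_L(n+1)$. A holomorphic form
extends across a divisor if and only if it is square-integrable. So
$\pi_*K_{X_L/L}\cong\O_L(n+1)$ is the sheaf of square-integrable
sections of $\det V^{1,0}$. This agrees with $\det E(V|_L)$ at $s$
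exactly when $\alpha(s)<1$, and it suffices to prove this inequality.

Under (K) at most one $\alpha_i$ is non-zero, and we are done. Under
(S), each $e_i\wedge dt$ is a square-integrable holomorphic two-form
on a punctured neighbourhood of the fibre over $s$, so it extends
across that fibre. The fibre contains a point at which $\pi$ is
smooth, and there $e_i$ is a regular relative one-form. Hence
$e_1\wedge\cdots\wedge e_n$ is a regular section of
$\pi_*K_{X_L/L}$, and $\alpha(s)<1$.
\end{prf}

For very general Lagrangian fibrations, the next lemma is proved with
the constant $12$ in~\cite{fwz1}, also by means of Zarhin's trick. The
inequality~(\ref{moment}) is a function field version of estimates of
Autissier~\cite{autissier} and de Jong and Shokrieh~\cite{djs}.

\begin{lem}
\label{conductor}
There is an absolute constant $C_0$ such that every sub-variation
$V'\subset V$ satisfies
$$\sum_{s\in L}\rk\bigl((T_s-1)|_{V'}\bigr)\leq C_0\deg E(V'|_L).$$
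\end{lem}

\begin{prf}
All notation in this proof refers to $V'|_L$. If one primitive $k$th
root of unity is an eigenvalue of $T_s$, then all of them are. For
$k\geq 3$ this gives
$$1>\alpha(s)\geq\frac{1+2+\cdots+\varphi(k)/2}{k}
>\frac{\varphi(k)^2}{8k},$$
where $\varphi$ is Euler's function. Hence $k$ is bounded, and
$T_s^{k_0}$ is unipotent for an absolute constant $k_0$. Put
$N_s=\log T_s^{k_0}$. Each non-zero $\alpha_i$ is at least $1/k_0$, so
\begin{equation}
\label{ranks}
\rk(T_s-1)\leq 2k_0\alpha(s)+\rk N_s.
\end{equation}

Let $Y$ be an abelian scheme with variation $V'|_L$. By
Zarhin~\cite{zarhin}, $Z=(Y\times\widehat{Y})^4$ is principally
polarized; let $r$ be its relative dimension. In a suitable symplectic
basis its period matrix near $s$ is $B_s\log t/2\pi i$ plus a
holomorphic function of $t^{1/k_0}$. Here $k_0B_s$ is an integral
positive semi-definite matrix of rank $8\rk N_s$. Define
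$$f_s(x)=\min_{v\in\Z^r}(x+v)^tB_s(x+v),\qquad x\in\R^r/\Z^r.$$
We claim that
\begin{equation}
\label{moment}
\sum_s\int_{\R^r/\Z^r}f_s\leq 8\int_L\Omega.
\end{equation}

Let $l$ be even, and let $C\rightarrow L$ be a finite cover on which
$Z$ has full level $2l^2$ structure. The squares of the theta
constants $\theta[a,b]$, with $a,b\in l^{-1}\Z^r/\Z^r$, are sections
of the Hodge line bundle of $Z$ (see Igusa~\cite{igusa}), which has
degree $8\deg(C/L)\int_L\Omega$. A change of symplectic basis permutes
the characteristics. At a point over $s$ with ramification index $k$,
in the basis chosen above, the Fourier expansion shows that
$\theta[a,b]^2$ vanishes to order at least $kf_s(a)$. The theta
constants that vanish identically give $l$-torsion points on the theta
divisor of a fixed smooth fibre, so their proportion tends to zero as
$l\rightarrow\infty$. Counting the zeros of the others, averaging, and
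letting $l\rightarrow\infty$ proves~(\ref{moment}).

Modulo its kernel, an integral form of rank $\rho>0$ defines a flat
torus of volume at least one. A ball of squared radius $\rho/8\pi e$
in $\R^\rho$ has volume at most $2^{-\rho}$. The mean squared distance
to the origin on this torus is therefore at least
$\rho/16\pi e>\rho/140$. Thus~(\ref{moment}) gives
$\sum_s\rk N_s\leq 140k_0\int_L\Omega$. By~(\ref{degree})
and~(\ref{ranks}) we can take $C_0=140k_0$.
\end{prf}

\subsection{Cohomology along lines}

From now on we also assume $\H^1(X,\O_X)=0$, so that $V$ has no
invariants. We write $j$ for the inclusion of a punctured curve in its
completion.

\begin{lem}
\label{factor}
There is a simple sub-variation $U\subset V$, of rank $2g>0$, such that
$$E(U|_L)\cong\O_L(2)\oplus\O_L(1)^{\oplus(g-1)}.$$
The Hodge structure $\H^1(L,j_*U)$ is of K3 type.
\end{lem}

\begin{prf}
Let $V'$ be a simple summand of $V$, and $E=E(V'|_L)$. By
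Zucker~\cite{zucker}, $\H^1(L,j_*V')$ is a polarized Hodge structure
of weight two, whose $(2,0)$-part is $\H^0(L,E\otimes K_L)$ with its
$L^2$-norm. Moreover, $\H^1(L,E\otimes K_L)$ is a Hodge piece of
$\H^2(L,j_*V')$, which is dual to the space of invariants and so
vanishes. Thus $E$ is a sum of line bundles of positive degree. Over
all summands of $V$ we obtain $n$ line bundles, of total degree $n+1$
by Lemma~\ref{height}. So exactly one has degree two, and the others
have degree one.
\end{prf}

The groups $\H^1(L,j_*U)$ form a variation $H$ on a dense open subset
of the Grassmannian $\Gr$ of lines. Let $\Pi\subset\P^n$ be a general
plane, and let $P\cong\P^1$ be the pencil of lines in $\Pi$ through a
general point. Then
$$H|_P=(\mbox{constant variation})\oplus W,$$
where $W$ has no invariants. The line bundle $H^{2,0}$ lies in exactly
one of these two summands. We treat the two cases in Sections~3
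and~5.

\section{$H^{2,0}$ constant}

\begin{lem}
\label{form}
If $H^{2,0}$ lies in the constant summand for a general pencil, then
$X$ carries a holomorphic two-form $\sigma\neq 0$ which vanishes on
the smooth fibres.
\end{lem}

\begin{prf}
The directions of general pencils span the tangent space of $\Gr$, so
$H^{2,0}$ is a flat subbundle of $H$. A general pencil meets every
boundary divisor, and does so transversally. The local monodromies of
$H^{2,0}$ are therefore trivial. Since $\Gr$ is simply-connected,
$H^{2,0}$ is spanned by an invariant class.

By the Leray spectral sequence, $H$ is a quotient of the variation
formed by the kernels of $\H^2(X_L,\Q)\rightarrow\H^2(X_t,\Q)$, where
$X_t$ is a smooth fibre. By semisimplicity we obtain a non-zero
invariant $(2,0)$-class on $X_L$ that vanishes on $X_t$. The $X_L$ are
the fibres of $\{(x,L)\mid\pi(x)\in L\}\rightarrow\Gr$. By the global
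invariant cycle theorem our class comes from a two-form on this total
space. The latter is a $\P^{n-1}$-bundle over $X$, so the form comes
from $X$.
\end{prf}

\begin{prp}
\label{symplectic}
In this case $X$ is an irreducible holomorphic symplectic manifold.
\end{prp}

\begin{prf}
By the decomposition theorem~\cite{beauville} there is an unramified
Galois cover $\tilde{X}=\prod X_k\rightarrow X$. Here $X_0$ is an
abelian variety, possibly a point, and every other factor is either
irreducible holomorphic symplectic or Calabi-Yau of dimension at least
three. The covering group $G$ permutes the factors and preserves
$X_0$. The pull-back of $\O(1)$ is an exterior product of line
bundles, since only $X_0$ has non-zero $\H^1$. So the Stein
factorization of $\tilde{X}\rightarrow\P^n$ is a product of maps
$X_k\rightarrow B_k$, and $\P^n=(\prod B_k)/G$.

Projective space has no non-constant morphism to a variety of smaller
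dimension. Hence the indices with $\dim B_k>0$ form a single
$G$-orbit $I$. The pull-back of $\sigma$ is a sum of forms $\sigma_k$
on the factors. It vanishes on the fibres, so $\sigma_k=0$ for
$k\notin I$, and therefore $\sigma_k\neq 0$ for all $k\in I$. There
are two possibilities.

First suppose that $I=\{0\}$. Then $B_0=X_0/F$ for an abelian
subvariety $F$. Since $\H^{1,1}(B_0)^G$ is one-dimensional,
$\mathrm{Lie}\,B_0$ is an irreducible $G$-module. Since
$\H^{2,0}(B_0)^G=0$, the form $\sigma_0$ does not come from $B_0$. It
therefore induces a non-zero equivariant map
$\mathrm{Lie}\,B_0\rightarrow(\mathrm{Lie}\,F)^*$, which must be
injective. As $\dim B_0=n$, we conclude that $\tilde{X}=X_0$ and that
$\sigma$ is non-degenerate.

Next suppose that $I$ consists of $r$ copies of an irreducible
holomorphic symplectic manifold $Z$. The maps $Z\rightarrow B_k$ are
not birational, for otherwise $\sum\sigma_k$ would descend to a
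non-zero two-form on $\P^n$. By~\cite{matsushita99} they are
Lagrangian fibrations. Counting dimensions gives $\tilde{X}=Z^r$, and
again $\sigma$ is non-degenerate.

In both cases $\pi$ is Lagrangian, so
$R^i\pi_*\O_X\cong\Omega^i_{\P^n}$ by
Matsushita~\cite{matsushita05}. Thus $\chi(\O_X)=n+1$ and
$h^{4,0}(X)=1$. The first equality excludes $\tilde{X}=X_0$. If
$r\geq 2$ and $\dim Z\geq 4$, then $\sum\sigma_k^2$ and
$(\sum\sigma_k)^2$ contradict the second. If $Z$ is a K3 surface, then
$r=n$ divides $|G|$ and $2^n=(n+1)|G|$, which is impossible for
$n\geq 2$. So $r=1$, and $n+1=\chi(\O_Z)=(n+1)|G|$ shows that $X=Z$.
\end{prf}

\section{Variations of K3 type}

In this section we prove Theorem~\ref{theta}. Fix $m$. If
$\rk(T_s-1)\leq m$, then the eigenvalues of $T_s$ are roots of unity
of degree at most $m$. So $T_s^k$ is unipotent, and
$\alpha(s)\in k^{-1}\Z$, for an integer $k$ depending only on $m$. An
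isometry with $\rk(T_s-1)=1$ is a reflection, so for $m=1$ we take
$k=2$.

Suppose first that $\Omega=0$. Then the Hodge decomposition is flat
and the monodromy is finite. If $\alpha(s)=0$, the image of $T_s-1$
consists of rational $(1,1)$-classes, so $T_s=1$. Every point that we
count therefore has $\alpha(s)\geq 1/k$, and the theorem follows
from~(\ref{degree}). We assume from now on that $\Omega\neq 0$.

\subsection{A Green function}

Let $\Lambda\subset W$ be the invariant lattice. Multiply the
polarization $Q$ by a real number, so that it is positive on $W^{1,1}$
and has determinant $\pm 1$ on $\Lambda$. Let $\Lambda^*\subset W_\R$
be the dual lattice for this $Q$. Both lattices have covolume one in
every Hodge metric. They need not be integral; using the two together
is what makes our estimates independent of the discriminant.

Write $Q(v)=Q(v,v)$ and $dd^c=\frac{i}{2\pi}\partial\bar{\partial}$.
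Let $\omega(t)$ be a local generator of $W^{2,0}$, and put
$h=-Q(\omega,\bar{\omega})$. For a flat real vector $v$, the squared
length of the projection of $v$ to $W^{2,0}\oplus W^{0,2}$ is
$$R(v)=2|Q(v,\omega)|^2/h,$$
and the Hodge norm is given by $\|v\|^2=Q(v)+2R(v)$. By hypothesis
$Q(v,\omega)$ does not vanish identically for non-zero $v$ in
$\Lambda$ or $\Lambda^*$. Following Kudla~\cite{kudla}, put
$$\xi(v)=e^{-\pi Q(v)}\beta(2\pi R(v)),\qquad
\beta(x)=\int_x^\infty e^{-u}\frac{du}{u}.$$
We consider the positive, single-valued function
$$\Xi=\sum_{v\in\Lambda\backslash 0}\xi(v)
+\sum_{v\in\Lambda^*\backslash 0}\xi(v).$$

\begin{lem}
This series converges in $L^1_{\mathrm{loc}}(C\backslash S)$.
\end{lem}

\begin{prf}
Let $K\subset W_\R$ be the space of flat vectors with
$Q(v,\omega)\equiv 0$. It is the largest real sub-variation of type
$(1,1)$, and its monodromy is relatively compact. Since $h^{2,0}=1$,
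the real variation $K^\perp$ is simple, hence isotypic as a local
system. Its monodromy is not relatively compact, because
$\Omega\neq 0$. So $K$ is the sum of the other isotypic components of
$W_\R$, and is defined over a number field.

As $K$ contains no non-zero lattice vector, Liouville's inequality
bounds the distance from such a vector $v$ to $K$ below by a constant
times a fixed negative power of $\|v\|$. On a small closed disc $D$,
the functions $Q(v,\omega)$ form a finite-dimensional space isomorphic
to $W_\R/K$, and $\int_D\log^+(1/|f|)$ is bounded on its unit
sphere. Since $\beta(x)\leq e^{-x}\log(1+1/x)$, we obtain
$$\int_D\xi(v)\leq c_1e^{-c_2\|v\|^2}\log(2+\|v\|).$$
Here the norm is taken at the centre of $D$, and $c_1,c_2>0$ are
independent of $v$. This is summable.
\end{prf}

\begin{lem}
\label{poisson}
On $C\backslash S$ we have $dd^c\Xi=2\Omega-Z$, where $Z$ is a
non-negative measure.
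\end{lem}

\begin{prf}
The vector $\eta=\partial_t\omega-(\partial_t\log h)\omega$ has type
$(1,1)$. With $d\mu=\frac{i}{2\pi h}dt\wedge d\bar{t}$, we have
$$\Omega=Q(\eta,\bar{\eta})\,d\mu,\qquad
\partial_t\log R(v)=\frac{Q(v,\eta)}{Q(v,\omega)},\qquad
dd^c\log R(v)=\mathrm{div}\,Q(v,\omega)+\Omega.$$
The first two derivatives of $\beta(2\pi R)$ with respect to $\log R$
are $-e^{-2\pi R}$ and $2\pi Re^{-2\pi R}$. Therefore
$$dd^c\xi(v)=\psi(v)-e^{-\pi Q(v)}\mathrm{div}\,Q(v,\omega),$$
where $\psi$ is the Kudla-Millson form
$$\psi(v)=\bigl(4\pi|Q(v,\eta)|^2-Q(\eta,\bar{\eta})\bigr)
e^{-\pi\|v\|^2}d\mu.$$

Fix a point of $C\backslash S$. The function
$(4\pi x^2-1)e^{-\pi x^2}$ is minus its own Fourier
transform. Splitting $\eta$ into real and imaginary parts, we see that
the same is true of $\psi$ on the Euclidean space
$(W_\R,\|\cdot\|)$. The Euclidean dual of $\Lambda$ is the image of
$\Lambda^*$ under the Weil operator, and $\psi$ is invariant under
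this operator. Poisson summation therefore gives
$$\sum_{v\in\Lambda}\psi(v)+\sum_{v\in\Lambda^*}\psi(v)=0.$$
Since $\psi(0)=-\Omega$, the terms with $v\neq 0$ add up to $2\Omega$.
\end{prf}

Near $s\in S$ let $\omega$ generate $E(W)$. The function
$\Xi+2\log(|t|^{2\alpha(s)}h)$ is superharmonic on the punctured disc
by Lemma~\ref{poisson}, and it is bounded below. So it extends to a
superharmonic function on the disc; let $\nu(s)\geq 0$ be its mass at
$s$. The second summand is $O(\log|\log|t||)$ and has no mass at
$s$. Consequently, an estimate $\Xi\geq c\log|t|^{-2}-O(1)$ implies
$\nu(s)\geq c$. Moreover, on the whole of $C$ we have
$dd^c\Xi=2\Omega-Z-\sum\nu(s)\delta_s$. Integrating and
using~(\ref{degree}) gives
\begin{equation}
\label{budget}
\sum_{s\in S}\bigl(\nu(s)+2\alpha(s)\bigr)\leq 2\deg E(W).
\end{equation}

\subsection{Short vectors}

It remains to bound the terms of~(\ref{budget}) from below. We do this
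by finding short vectors in $\Lambda$ or in $\Lambda^*$.

\begin{lem}
\label{covolume}
Let $\Phi$ be an endomorphism of $\Lambda$ of rank $\rho>0$, with
$Q$-adjoint $\Phi^\dagger$. Put $M=\Lambda\cap\Phi(W_\R)$ and
$M'=\Lambda^*\cap\Phi^\dagger(W_\R)$. In any Hodge metric,
$$\mathrm{covol}(M)\,\mathrm{covol}(M')\leq\|\Phi\|^\rho,$$
where $\|\Phi\|$ is the operator norm.
\end{lem}

\begin{prf}
The form $Q$ identifies $M'$ isometrically with the dual of
$\Lambda/\ker\Phi$. So the latter has covolume
$1/\mathrm{covol}(M')$, and $\Phi$ maps it onto a sublattice of finite
index in $M$.
\end{prf}

\begin{lem}
\label{local}
If $1\leq\rk(T_s-1)\leq m$, then $\nu(s)+2\alpha(s)$ is bounded below
by a positive constant depending only on $m$. For $m=1$ it is at least
$2e^{-2\pi}$.
\end{lem}

\begin{prf}
If $\alpha(s)\neq 0$ then $2\alpha(s)\geq 2/k$. So assume
$\alpha(s)=0$.

First suppose that $T_s$ has finite order. After the base change
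$t=\tau^k$ the variation extends over $\tau=0$, where $T_s$ is a Hodge
isometry acting trivially on $W^{2,0}$. Apply Lemma~\ref{covolume} at
this point to $\Phi=T_s-1$, which has norm at most two. The lattices
$M$ and $M'$ consist of $(1,1)$-classes, and one of them has covolume
at most $2^{\rho/2}$. By Minkowski's theorem it contains a vector $v$
with $0<Q(v)\leq 2m$. Since $R(v)=O(|\tau|^2)$, we have
$$\xi(v)+\xi(-v)\geq\frac{2}{k}e^{-\pi Q(v)}\log|t|^{-2}-O(1).$$
Thus $\nu(s)\geq 2e^{-2\pi m}/k$.

When $m=1$, the generators $v\in M$ and $v'\in M'$ satisfy
$Q(v)Q(v')\leq 4$. Using both of them gives
$$\nu(s)\geq e^{-\pi Q(v)}+e^{-\pi Q(v')}\geq 2e^{-2\pi}.$$
The last inequality is clear if $Q(v)$ or $Q(v')$ is less than
$1/\pi$. Otherwise it follows from the convexity of
$u\mapsto\exp(-\pi e^u)$ in the range $\pi e^u\geq 1$.

Now suppose that $N=\log T_s^k$ is non-zero. Since $h^{2,0}=1$, either
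$N^2=0$ and $N$ has rank two, or $N^3=0$ and $N^2$ has rank one. Take
$\Phi=T_s^k-1=N$ in the first case and $\Phi=(T_s^k-1)^2=N^2$ in the
second. Put $y=\log|t|^{-2}/4\pi k$. By the $\mathrm{SL}_2$-orbit
theorem~\cite{schmid}, as $t\rightarrow 0$ the number $y\|N\|$ tends
to the norm of the standard nilpotent element of $\mathfrak{sl}_2$ in
a sum of representations of dimension at most three. This norm is at
most $\sqrt{2}$. So $\|N\|\leq 2/y$ for small $t$.

By Lemma~\ref{covolume}, at each such $t$ one of $M$ and $M'$ has
covolume at most $2/y$. Its rank is one or two, so by Blichfeldt's
theorem it contains at least $y/3$ vectors with $\|v\|\leq 1$. Each
non-zero one has $\xi(v)\geq\epsilon:=e^{-\pi}\beta(2\pi)$. Hence
$\Xi\geq\epsilon(y/3-1)$, and $\nu(s)\geq\epsilon/12\pi k$.
\end{prf}

Theorem~\ref{theta} follows from~(\ref{budget}) and
Lemma~\ref{local}.

\section{$H^{2,0}$ non-constant}

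We return to the notation of Subsection~2.2, and suppose that
$H^{2,0}$ lies in $W$. Our aim is to bound $g$. Let
$\Delta_U\subset\Delta$ be the union of the components around which
$U$ has non-trivial monodromy. Write
$\Gamma=\Delta_U\cap\Pi=\bigcup\Gamma_i$, and let $d_i$ be the rank of
$T-1$ on $U$ around the component $\Gamma_i$.

\begin{lem}
\label{one}
We have $\deg E(W)\leq 1$.
\end{lem}

\begin{prf}
Otherwise $E(W)\otimes K_P$ has a non-zero section. The fibre of
$W^{2,0}$ at $L$ is the space of square-integrable holomorphic
one-forms on $L$ with values in $U^{1,0}$. So our section is a
holomorphic two-form with values in $U^{1,0}$ on the complement of a
curve in $\Pi$. It is square-integrable by Fubini's theorem. Its
restriction to almost every line $L'\subset\Pi$ is then a non-zero
section of $E(U|_{L'})\otimes\O(-3)$. This contradicts
Lemma~\ref{factor}.
\end{prf}

\subsection{Projective duality}

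The pencil $P$ is a general line in the dual plane $\Pi^*$. We also
write $W$ for the non-constant part of $H$ on $\Pi^*$. Let
$\Sigma\subset\Pi^*$ be the union of the curves around which $W$ has
non-trivial monodromy. The {\em weight\/} of a component of $\Sigma$
is the rank of $T-1$ around it.

\begin{lem}
\label{radon}
\begin{enumerate}
\item The local system $W$ is isotypic, and
  $\dim\H^1(P,j_*W)\geq 2g$.
\item If $\Gamma_i$ is not a line, its dual curve is a component of
  $\Sigma$ of weight $d_i$.
\item Every other component of $\Sigma$ is the line $p^*$ dual to a
  point $p\in\Gamma$. Its weight satisfies
  $\mu_p\leq\sum_id_i\,\mathrm{mult}_p\Gamma_i-1$.
\item If $\Gamma_i$ is a line, its dual point is a singular point of
  $\Sigma$.
\end{enumerate}
\end{lem}

\begin{prf}
We use two properties of the Radon transform, i.e., of pull-back to
the incidence variety in $\Pi\times\Pi^*$ followed by push-forward,
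shifted by one. It induces an equivalence between the categories of
perverse sheaves on $\Pi$ and $\Pi^*$ modulo constant sheaves, with
inverse the transform in the other direction
(Brylinski~\cite[Section~5]{brylinski}). On characteristic cycles
modulo the zero section, it sends the conormal variety of a subvariety
to the conormal variety of its dual, with the same
multiplicity~\cite{brylinski,ernstrom}.

Let $\F$ be the intersection complex of $U|_\Pi$. It is isotypic and
non-constant, since $U$ is a simple variation without invariants. By
the decomposition theorem and the first property, its transform is a
sum of shifted constant sheaves and one isotypic non-constant perverse
sheaf. At a general line $L$ the stalk of the transform is
$\H^1(L,j_*U)$. Since $W\neq 0$, the non-constant summand is the
intersection complex of $W$. Transforming back shows that a general
fibre of $U$ is a summand of $\H^1(P,j_*W)$. This proves part one.

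In the characteristic cycle of the intersection complex of a local
system on a surface, the conormal variety of a curve has multiplicity
$\rk(T-1)$. The conormal variety of a point can occur only at a
singular point of the ramification curve. The second property now
gives parts two to four, with $\mu_p$ equal to the multiplicity of
$T^*_p\Pi$ for $\F$. To bound it, let $D$ be the intersection of a
small ball around $p$ with a general line passing close to $p$. Then
$$\mu_p=\chi(\F_p)-\chi(D,\F)
=\chi(\F_p)-2g+\sum_id_i\,\mathrm{mult}_p\Gamma_i.$$
The stalk $\F_p$ has cohomology in degrees $-2$ and $-1$, the first
being the local invariants of $U$. So $\chi(\F_p)\leq 2g-1$.
\end{prf}

\begin{lem}
\label{light}
The components of $\Sigma$ of weight at most $m$ have total degree at
most $c(m)$.
\end{lem}

\begin{prf}
Let $W'\subset W|_P$ be the orthogonal complement of the rational
vectors that are everywhere of type $(1,1)$. Then $E(W')=E(W)$. Since
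$W|_P$ is isotypic, a local monodromy that is non-trivial on $W$ is
non-trivial on $W'$. Now apply Theorem~\ref{theta} to $W'$, and use
Lemma~\ref{one}.
\end{prf}

\begin{prp}
\label{mild}
Under hypothesis (M) we have $g\leq 264$.
\end{prp}

\begin{prf}
By Lemma~\ref{radon} all components of $\Sigma$ have weight one, so
$\deg\Sigma\leq 535$. A variation of K3 type of rank two has monodromy
in $\mathrm{SO}(2)$, which contains no reflections. Hence
$\rk W\geq 3$. As $W$ has no invariants, the Euler characteristic of
$j_*W$ gives
$$2g\leq\dim\H^1(P,j_*W)=\deg\Sigma-2\rk W\leq 529.$$
\end{prf}

\subsection{The discriminant locus}

In general $\Sigma$ may have components of large weight, and we argue
differently. Let $\delta$ be the total degree of the non-linear
components of $\Delta_U$. Let $u$ be the dimension of the space of
linear forms spanned by the equations of its linear components. We
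will bound $u+\delta$ from both sides.

\begin{lem}
\label{lower}
We have $g+1\leq u+\delta$.
\end{lem}

\begin{prf}
Write $V=U\oplus U'$. The Deligne extensions in codimension one extend
$\det U^{1,0}$ to $\O_{\P^n}(g+1)$ and $\det U'^{1,0}$ to
$\O_{\P^n}(n-g)$. Let $e^{-\phi}$ and $e^{-\phi'}$ be the squared
Hodge norms of local generators. The functions $\phi$ and $\phi'$ are
plurisubharmonic off $\Delta$, and bounded above near general points
of $\Delta$ by Schmid's estimates. So they extend as plurisubharmonic
functions everywhere. By the proof of Lemma~\ref{height}, the product
of our two line bundles is $\pi_*K_{X/\P^n}$. Thus $e^{-\phi-\phi'}$
is, up to a smooth positive factor, the density of the push-forward of
the volume form of $X$. It is locally integrable, and hence so is
$e^{-\phi}$.

Put $c=u+\delta$. Then $c\geq 1$ since $U$ is not constant, and we may
assume $c\leq n$. Restrict to a general linear subspace $\P^c$; by
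Fubini's theorem we can choose it so that $e^{-\phi}$ remains locally
integrable. Our linear forms cut out a subspace
$\P^\delta\subset\P^c$. Let $F$ be the equation of the non-linear part
of $\Delta_U$. For $x\notin\Delta_U$, the identity $F(x+tq)=F(x)$ in
$t$ amounts to $\delta$ homogeneous equations in $q$. So it has a
solution $q\in\P^\delta$. The line joining $x$ and $q$ then meets
$\Delta_U$ only at $q$.

Such lines therefore cover $\P^c$. Choose a smooth family of them, of
dimension $c-1$, whose total space is generically finite over
$\P^c$. On a general line $\ell$ of the family, the Jacobian of this
map is a non-zero section $J$ of $\det N_{\ell/\P^c}\cong\O(c-1)$. By
change of variables and Fubini's theorem, $|J|^2e^{-\phi}$ is locally
integrable on almost every $\ell$.

The variation $U$ is constant on $\ell\backslash q\cong\C$. So all the
curvature of $\O(g+1)|_\ell$ is concentrated at $q$, and
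$e^{-\phi}\asymp|t|^{-2(g+1)}$ in a coordinate $t$ at $q$. Hence $J$
vanishes to order at least $g+1$ at $q$, and $g+1\leq c-1$.
\end{prf}

Fix an even integer $m\geq 8C_0+2$, where $C_0$ is the constant of
Lemma~\ref{conductor}, and an integer $a\geq c(m)$.

\begin{lem}
\label{upper}
We have $u+\delta\leq 2a^4+2a^2+(g+1)/2$.
\end{lem}

\begin{prf}
Let $\Sigma'$ be the union of the components of $\Sigma$ of weight at
most $m$. It has degree at most $a$ by Lemma~\ref{light}. By
biduality, the non-linear $\Gamma_i$ with $d_i\leq m$ have total
degree at most $a^2$. Moreover, Lemma~\ref{conductor} gives
\begin{equation}
\label{total}
\sum_id_i\deg\Gamma_i\leq C_0(g+1).
\end{equation}
Under (S) we have $u=0$ and $\delta\leq a^2+C_0(g+1)/m$, which
suffices.

Under (K) all $d_i\leq 2$, so $\delta\leq a^2$. It remains to bound
$u$. Call $p\in\Gamma$ {\em heavy\/} if $\mu_p>m$. The components of
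$\Sigma$ outside $\Sigma'$ are the duals of the heavy points. By part
four of Lemma~\ref{radon}, each line in $\Gamma$ either passes through
a heavy point or is dual to a singular point of $\Sigma'$. There are
at most $a^2$ lines of the second kind.

Since $\Pi$ is general, the equations of the hyperplanes in $\Delta_U$
through a given point of $\Pi$ span a space of dimension at most
two. The non-linear part of $\Gamma$ has at most $a^4$ singular
points, and the hyperplanes through these contribute at most $2a^4$ to
$u$. Every other heavy point lies on at least $m/2$ lines of $\Gamma$,
by part three of Lemma~\ref{radon}.

Go through these remaining points in turn, adding the equations of
their hyperplanes to the span obtained so far. If the span grows at a
point, then at most one of its hyperplanes was already in the span. So
the dimension grows by at most two, while the span acquires at least
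$m/2-1\geq 4C_0$ new components of $\Delta_U$. By~(\ref{total}) this
happens at most $(g+1)/4$ times. Altogether
$u\leq a^2+2a^4+(g+1)/2$.
\end{prf}

We can now prove Theorem~\ref{dichotomy}, with $n_0=4a^4+4a^2$. If
$H^{2,0}$ lies in the constant summand, then $X$ is irreducible
holomorphic symplectic by Proposition~\ref{symplectic}. Otherwise
Lemmas~\ref{lower} and~\ref{upper} give $g<n_0$, and under (M)
Proposition~\ref{mild} gives $g\leq 264$. The sub-variation $U$
defines the required abelian subvariety of $A$.

To deduce Theorem~\ref{main}, suppose that $\pi$ is simple and
satisfies (K). By Lemma~\ref{height}, $V$ is not constant. Being
simple, it has no invariants, so $\H^1(X,\O_X)=0$. For $n>n_0$ the
second alternative of Theorem~\ref{dichotomy} is impossible.

Conversely, let $X$ be irreducible holomorphic symplectic. The
monodromy invariants in $\H^2$ of a smooth fibre are
one-dimensional~\cite{matsushita16}. A splitting of $V$ would give two
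independent invariant classes, so $\pi$ is simple. Over a general
point of $\Delta$, the N{\'e}ron model of $A$ has abelian part of
dimension at least $n-1$; this belongs to the description of general
singular fibres by Matsushita~\cite{matsushita05}, Hwang and
Oguiso~\cite{ho}, and Kim~\cite{kim}. So $T$ fixes a subspace of
dimension at least $2n-2$, which is (K).

\section{Examples}

\begin{exm}
Simplicity is needed in every dimension. We extend the construction in
Section~7 of~\cite{sawon}. Take smooth Weierstrass models
$\pi_i:X_i\rightarrow\P^n$ with general coefficients and
$R^1\pi_{i*}\O_{X_i}\cong\O(-a_i)$, where
$(a_1,\ldots,a_n)=(2,1,\ldots,1)$. After moving them by general
automorphisms of $\P^n$, their fibre product $X$ is smooth by
Kleiman's transversality theorem, and satisfies (K). Its canonical
bundle is trivial because $\sum a_i=n+1$. For $0<p<n$ the sheaf
$R^p\pi_*\O_X$ is a sum of line bundles $\O(-b)$ with $0<b\leq n$. So
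$\H^k(X,\O_X)=0$ for $0<k<2n$, and $X$ is not symplectic. Here $g=1$.
\end{exm}

\begin{exm}
The base cannot be replaced by a quadric. Let $M$ be the moduli space
of stable one-dimensional sheaves on $\P^2$ of degree $e\geq 4$ and
Euler characteristic one, and put $r=(e-1)(e-2)/2$. Then $M$ is smooth
and projective, it is fibred by Jacobians of plane curves over
$|\O(e)|\cong\P^{r+3e-1}$, and $K_M$ is the pull-back of
$\O(-3e)$~\cite{lepotier,woolf}. Let $X$ be the preimage of a general
quadric in a general linear subspace $\P^{r+1}$. By Bertini's theorem
and adjunction, $X$ is a smooth $2r$-fold with trivial canonical
bundle. Its monodromy is that of all plane curves of degree $e$, which
is irreducible, and $\rk(T-1)=1$. However, $X$ is not irreducible
holomorphic symplectic, since a smooth base would then have to be
$\P^r$ by Hwang~\cite{hwang}.
\end{exm}

\begin{exm}
Some lower bound on $n$ is needed. Markushevich's
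four-folds~\cite{markushevich} are the compactified Jacobians of the
curves $y^2=\sum_{i=0}^6s_iz^i$, where $s_i$ is a general form of
degree $i$ on $\P^2$. They satisfy (K), and they are Calabi-Yau
four-folds by~\cite{sawon}. The values of the $s_i$ at one point are
arbitrary, so a very general member of this family has a simple
fibre. Its fibration is therefore simple.
\end{exm}

\begin{rmk}
For fibrations with a section, Theorem~\ref{dichotomy} leaves out only
those for which $\Delta$ contains a hyperplane and some local
monodromy has $\rk(T-1)>2$. We do not know whether its conclusion
holds for these as well.
\end{rmk}

\end{document}
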